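\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Par}{\mathcal{P}}
\newcommand{\Var}{\operatorname{Var}}

\title{Finite field restriction estimates based on pairwise independence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short, self-contained proof of Lewko's theorem that the extension operator of the odd dimensional paraboloid, over finite fields in which $-1$ is a square, is bounded below the Stein-Tomas exponent $\frac{2d+2}{d-1}$. A variance computation replaces the Kakeya estimates, the incidence geometry and the induction on dimension. The argument reaches the exponent $\frac{2d+4}{d}$ in every dimension $d\geq 3$ and over every finite field of odd characteristic.
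\end{abstract}

\section{Introduction}

Mockenhaupt and Tao \cite{MT} proposed the finite field restriction problem as a model for its Euclidean counterpart. The model is closest to the original when the surface contains large affine subspaces, which act like Euclidean caps and make the Stein-Tomas inequality the best possible $L^2$ estimate. Lewko \cite{LewK} passed this barrier with the help of Kakeya maximal estimates. The purpose of this note is to pass it using only orthogonality of characters and the Cauchy-Schwarz inequality.

Let $\F$ be a finite field of odd order $q$, and let $e$ be a non-trivial additive character of $\F$. For $d\geq 3$, the paraboloid $\Par=\{(\xi,\xi\cdot\xi):\xi\in\F^{d-1}\}$ carries the uniform probability measure $d\sigma$, while $\F^d$ carries counting measure $dx$. The extension of $f:\Par\to\mathbb{C}$ is
\[
(fd\sigma)^{\vee}(x)=\frac{1}{|\Par|}\sum_{\omega\in\Par}f(\omega)e(x\cdot\omega),\qquad x\in\F^d .
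\]
Write $\mathcal{R}^*(r\to p)$ for the norm of this operator from $L^r(\Par,d\sigma)$ to $L^p(\F^d,dx)$. One seeks bounds on $\mathcal{R}^*(r\to p)$ that are uniform in $\F$. The Stein-Tomas method gives such a bound for $r=2$ and $p=\frac{2d+2}{d-1}$, and it is conjectured that $p$ can be lowered to $\frac{2d}{d-1}$ for suitable $r$; see \cite{MT}.

Most progress has come in cases where one may keep $r=2$. In even dimensions the sharp $L^2$ exponent $p=\frac{2d+4}{d}$ was obtained by Iosevich, Koh and Lewko \cite{IKL} for $d\geq8$, by Lewko \cite{LewB2} for $d=6$, and by Rudnev and Shkredov \cite{RS} for $d=4$ over prime fields. When $d=3$ and $-1$ is not a square, Lewko \cite{LewB} obtained $p>\frac{32}{9}$. Over prime fields, new Szemer\'edi-Trotter theorems of Lewko \cite{LewST} and of Miao and Xie \cite{MX} extend this to $p>\frac{10}{3}$.

When $d$ is odd and $-1$ is a square, $\Par$ contains subspaces of dimension $\frac{d-1}{2}$, and any improvement in $p$ requires $r>2$. The main theorem of \cite{LewK} provides such an improvement.

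\begin{theorem}[Lewko]\label{thm:main}
Let $d\geq3$ be odd. There is a $\delta_d>0$ such that, whenever $-1$ is a square in $\F$,
\[
\|(fd\sigma)^{\vee}\|_{L^{\frac{2d+2}{d-1}-\delta_d}(\F^d,dx)}\lesssim_d\|f\|_{L^{\frac{2d+2}{d-1}}(\Par,d\sigma)} .
\]
\end{theorem}

The proof in \cite{LewK}, which is the only earlier one we know, has two main parts. One is a structure theorem for subsets of quadratic surfaces with large additive energy, proved by induction on dimension. The other is a mixed norm estimate derived from the Kakeya maximal theorem of Ellenberg, Oberlin and Tao \cite{EOT}. That proof allows $\delta_3$ slightly above $\frac25$ and any $\delta_5<\frac1{16}$, with recursively defined values in higher dimensions. We will deduce Theorem \ref{thm:main} from the following inequality.

\begin{theorem}\label{thm:refined}
For every $d\geq3$, every finite field $\F$ of odd order and every $f:\Par\to\mathbb{C}$,
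\begin{equation}\label{eq:refined}
\|(fd\sigma)^{\vee}\|_{L^{\frac{2d+4}{d}}(\F^d,dx)}\leq 3\,\|f\|_{L^2(\Par,d\sigma)}^{\frac{d+1}{d+2}}\,\|f\|_{L^\infty(\Par,d\sigma)}^{\frac{1}{d+2}} .
\end{equation}
Consequently $\mathcal{R}^*\big(r\to\frac{2d+4}{d}\big)\lesssim_{d,r}1$ for all $r>\frac{2d+4}{d+1}$.
\end{theorem}

In particular, Theorem \ref{thm:main} holds with
\[
\delta_d=\frac{4}{d(d-1)},
\]
so that $\delta_3=\frac23$ and $\delta_5=\frac15$. The exponent $\frac{2d+4}{d}$ is the threshold that Tao \cite{Tao} reached for the Euclidean paraboloid by the bilinear method. The proofs of both theorems use no outside results.

\section{Overview of the proof}

The extension $u=(fd\sigma)^\vee$ has the form $u(x)=\langle f,\phi_x\rangle$, where the $\phi_x$ are characters restricted to $\Par$. Given a level set $E$ of $u$, let $T$ be the sum of the orthogonal projections onto the vectors $\phi_y$, $y\in E$. We must bound $\langle Tf,f\rangle=\sum_{x\in E}|u(x)|^2$. The Stein-Tomas argument \cite{Tomas,MT} does so through the operator norm of $T$, and thus sees only the $L^2$ norm of $f$.

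We show instead that, on average with respect to the weight $|u(x)|^2$, the vectors $\phi_x$ are close to being eigenvectors of $T$. The squared error is the variance of the function $\overline{\phi_x}\,T\phi_x$ of $\xi\in\F^{d-1}$. This function is a sum of terms, each depending on a single linear form in $\xi$. Non-proportional linear forms are pairwise independent, so the variance splits into a sum over directions. As a function of $x$, the contribution of one direction has fewer than $q$ frequencies. When $f$ is bounded, so few frequencies are almost orthogonal in $L^2(|u|^2dx)$, and Plancherel's theorem finishes the estimate.

The closest precedent we know for the splitting by direction is Lewko's bilinear method in three dimensions \cite{LewB,LewB2}. There the interaction of two horizontal slices is reduced to a count of pairs of parallel differences, which is then estimated combinatorially. The variance bound can also be read as a bound for the trace of a product of three weighted operators like $T$. Trace ideal estimates for such operators were used by Frank and Sabin \cite{FS} to refine the Euclidean Strichartz inequality.

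\section{Notation}

We write $X\lesssim_a Y$ if $X\leq CY$ with $C$ depending only on $a$. Set $N=|\Par|=q^{d-1}$, and identify $\F^{d-1}$ with $\Par$ by means of $\gamma(\xi)=(\xi,\xi\cdot\xi)$. The symbol $\E$ denotes the average over $\F^{d-1}$. For functions on $\F^{d-1}$ we put $\langle f,g\rangle=\E f\overline g$ and $\Var f=\E|f-\E f|^2$, and $\|f\|_r$ is the $L^r(\Par,d\sigma)$ norm. For a function $F$ on $\F^d$ we put $\widehat F(\zeta)=\sum_xF(x)e(-x\cdot\zeta)$, so that $\sum_\zeta|\widehat F(\zeta)|^2=qN\sum_x|F(x)|^2$. Finally, for $x\in\F^d$,
\[
\phi_x(\xi)=e(-x\cdot\gamma(\xi)),\qquad u(x)=(fd\sigma)^\vee(x)=\langle f,\phi_x\rangle .
\]
We will use the identity
\begin{equation}\label{eq:diff}
\gamma(\xi)-\gamma(\xi-k)=(k,\;2k\cdot\xi-k\cdot k).
\end{equation}

\section{Two standard computations}

Both lemmas in this section are routine; compare \cite{MT}. The first is the evaluation of a Gauss sum.

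\begin{lemma}\label{lem:gauss}
Let $x\neq y$ be points of $\F^d$. Then $|\langle\phi_x,\phi_y\rangle|^2\leq 1/N$.
\end{lemma}

\begin{proof}
Write $y-x=(a,t)$, so that $\langle\phi_x,\phi_y\rangle=\E_\xi\, e(a\cdot\xi+t\,\xi\cdot\xi)$. If $t=0$ then $a\neq0$ and this vanishes. If $t\neq0$, its squared modulus is
\[
\E_h\, e(a\cdot h+t\,h\cdot h)\,\E_\xi\, e(2t\,h\cdot\xi)=1/N,
\]
since only $h=0$ contributes.
\end{proof}

The second lemma is where the $L^\infty$ norm of $f$ enters.

\begin{lemma}\label{lem:weight}
We have $\sum_x|u(x)|^2=q\|f\|_2^2$. Moreover, if $Z\subset\F^d$ has at most $q$ elements, then for any complex numbers $a_\zeta$,
\[
\sum_{x\in\F^d}|u(x)|^2\Big|\sum_{\zeta\in Z}a_\zeta e(x\cdot\zeta)\Big|^2\leq 2q\|f\|_\infty^2\sum_{\zeta\in Z}|a_\zeta|^2 .
\]
\end{lemma}

\begin{proof}
Orthogonality of characters gives
\[
\widehat{|u|^2}(\zeta)=\frac qN\sum_{\gamma(\xi)-\gamma(\eta)=\zeta}f(\xi)\overline{f(\eta)} .
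\]
At $\zeta=0$ this equals $q\|f\|_2^2$. Let $\zeta=(k,\tau)\neq0$. If $k=0$ the sum is empty. If $k\neq0$, then $\eta=\xi-k$ and \eqref{eq:diff} confines $\xi$ to a hyperplane, so the sum has $N/q$ terms. Hence $\big|\widehat{|u|^2}(\zeta)\big|\leq\|f\|_\infty^2$ for all $\zeta\neq0$. Expanding the square, we find that the left side of the claimed inequality is at most
\[
q\|f\|_2^2\sum_{\zeta\in Z}|a_\zeta|^2+\|f\|_\infty^2\Big(\sum_{\zeta\in Z}|a_\zeta|\Big)^2 .
\]
Now use $\|f\|_2\leq\|f\|_\infty$ in the first term and Cauchy-Schwarz in the second.
\end{proof}

\section{A variance estimate}

Fix a set $E\subseteq\F^d$, and define a self-adjoint operator on $L^2(\Par,d\sigma)$ by
\[
Tg=\sum_{y\in E}\langle g,\phi_y\rangle\phi_y .
\]
For $x\in\F^d$ we write
\begin{equation}\label{eq:split}
T\phi_x=c_x\phi_x+\psi_x,\qquad c_x=\langle T\phi_x,\phi_x\rangle=\sum_{y\in E}|\langle\phi_x,\phi_y\rangle|^2 .
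\end{equation}
Lemma \ref{lem:gauss} shows that $0\leq c_x\leq1+|E|/N$. The following bound for the remainder is the main step.

\begin{proposition}\label{prop:var}
For every $f$ and every $E$,
\[
\sum_{x\in\F^d}|u(x)|^2\|\psi_x\|_2^2\leq\frac{2q}{N}\,|E|\,\|f\|_\infty^2 .
\]
\end{proposition}

\begin{proof}
Let $V_x=\overline{\phi_x}\,T\phi_x$. Then $\E V_x=c_x$, and since $|\phi_x|=1$ everywhere, $\|\psi_x\|_2^2=\Var V_x$. Denote the vector in \eqref{eq:diff} by $\zeta_k(\xi)$. Writing out the definition of $T$ and substituting $\eta=\xi-k$ gives
\[
V_x(\xi)=\E_\eta\sum_{y\in E}e\big((x-y)\cdot(\gamma(\xi)-\gamma(\eta))\big)
=\frac1N\sum_{k\in\F^{d-1}}\widehat{1_E}(\zeta_k(\xi))\,e(x\cdot\zeta_k(\xi)).
\]
The term $k=0$ is the constant $|E|/N$. We group the other terms according to the line $\ell$ through the origin that contains $k$:
\[
V_x=\frac{|E|}{N}+\sum_\ell V_{x,\ell},\qquad
V_{x,\ell}(\xi)=\frac1N\sum_{k\in\ell\setminus\{0\}}\widehat{1_E}(\zeta_k(\xi))\,e(x\cdot\zeta_k(\xi)).
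\]
If $v$ spans $\ell$, then by \eqref{eq:diff} the function $V_{x,\ell}$ depends on $\xi$ only through $v\cdot\xi$. If $v'$ spans a different line, the linear map $\xi\mapsto(v\cdot\xi,v'\cdot\xi)$ is onto $\F^2$, so its value is uniformly distributed when $\xi$ is. For fixed $x$ the random variables $V_{x,\ell}$ are therefore pairwise independent, and
\begin{equation}\label{eq:indep}
\|\psi_x\|_2^2=\sum_\ell\Var V_{x,\ell}\leq\sum_\ell\E_\xi|V_{x,\ell}(\xi)|^2 .
\end{equation}

Now fix $\ell$ and $\xi$. The $q-1$ frequencies $\zeta_k(\xi)$, $k\in\ell\setminus\{0\}$, are distinct, so Lemma \ref{lem:weight} gives
\[
\sum_x|u(x)|^2|V_{x,\ell}(\xi)|^2\leq\frac{2q\|f\|_\infty^2}{N^2}\sum_{k\in\ell\setminus\{0\}}\big|\widehat{1_E}(\zeta_k(\xi))\big|^2 .
\]
Average this over $\xi$ and sum over $\ell$. For $k\neq0$ the last coordinate of $\zeta_k(\xi)$ is uniformly distributed in $\F$. Hence \eqref{eq:indep} and Plancherel's theorem yield
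\[
\sum_x|u(x)|^2\|\psi_x\|_2^2\leq\frac{2\|f\|_\infty^2}{N^2}\sum_{k\neq0}\sum_{\tau\in\F}\big|\widehat{1_E}(k,\tau)\big|^2\leq\frac{2\|f\|_\infty^2}{N^2}\,qN|E| . \qedhere
\]
\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:refined}}

\begin{proof}[Proof of Theorem \ref{thm:refined}]
Normalize $\|f\|_2=1$, so that $|u|\leq1$ and $B:=\|f\|_\infty\geq1$. For $s>0$ let
\[
E=\{x:|u(x)|^2>s\},\qquad m=m(s)=\sum_{x\in E}|u(x)|^2 .
\]
Then $|E|\leq m/s$, and $m\leq q$ by Lemma \ref{lem:weight}. With $T$ the operator attached to $E$, we have $m=\langle Tf,f\rangle\leq\|Tf\|_2$. Since $Tf=\sum_{x\in E}u(x)\phi_x$ and $T$ is self-adjoint, \eqref{eq:split} gives
\[
m^2\leq\langle Tf,Tf\rangle=\sum_{x\in E}\overline{u(x)}\,\langle f,T\phi_x\rangle
\leq\sum_{x\in E}c_x|u(x)|^2+\sum_{x\in E}|u(x)|\,\|\psi_x\|_2 .
\]
The first sum on the right is at most $(1+|E|/N)m\leq m+|E|q/N$. The second is at most $B(2q/N)^{1/2}|E|$, by Cauchy-Schwarz and Proposition \ref{prop:var}. As $q/N=q^{2-d}\leq1\leq B$, it follows that $m^2\leq m+3Bq^{1-d/2}|E|$. Using $|E|\leq m/s$, we conclude that
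\begin{equation}\label{eq:level}
m(s)\leq1+\frac{3qs_0}{s},\qquad\text{where } s_0=Bq^{-d/2}.
\end{equation}

Put $\theta=2/d\leq2/3$, and note that $qs_0^\theta=B^\theta$. We use $m(s)\leq q$ for $s\leq s_0$ and \eqref{eq:level} for $s>s_0$ to get
\begin{align*}
\sum_x|u(x)|^{2+2\theta}=\int_0^1\theta s^{\theta-1}m(s)\,ds
&\leq qs_0^\theta+1+3qs_0\int_{s_0}^\infty\theta s^{\theta-2}\,ds\\
&=1+\Big(1+\frac{3\theta}{1-\theta}\Big)B^\theta\leq8B^\theta .
\end{align*}
Since $2+2\theta=\frac{2d+4}{d}$, $\frac{\theta}{2+2\theta}=\frac1{d+2}$ and $\sqrt8<3$, this proves \eqref{eq:refined}.

For the second assertion let $r>r_0:=\frac{2d+4}{d+1}$. We may assume that $r<\infty$ and $\|f\|_r=1$. Write $f=\sum_{j\geq0}f_j$, where $f_0$ is the part of $f$ on which $|f|\leq1$, and $f_j$, for $j\geq1$, is the part on which $2^{j-1}<|f|\leq2^j$. Then $\|f_j\|_\infty\leq2^j$ and $\|f_j\|_2\lesssim_r2^{j(1-r/2)}$. By \eqref{eq:refined},
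\[
\|(f_jd\sigma)^\vee\|_{L^{\frac{2d+4}{d}}(\F^d,dx)}\lesssim_r2^{j(1-\frac r2)\frac{d+1}{d+2}+\frac{j}{d+2}}=2^{j(1-r/r_0)},
\]
and these bounds are summable in $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Theorem \ref{thm:refined} with $r=\frac{2d+2}{d-1}$. This is permitted because $2+\frac4{d-1}>2+\frac2{d+1}=\frac{2d+4}{d+1}$. Finally, $\frac{2d+4}{d}=\frac{2d+2}{d-1}-\frac{4}{d(d-1)}$.
\end{proof}

\section{Further remarks}

\begin{enumerate}
\item The proof applies to the graph of any non-degenerate quadratic form $\xi\circ\xi$, for example to the hyperbolic paraboloid. One replaces the dot product by $\circ$ in \eqref{eq:diff} and in the terms arising from $\xi\cdot\xi$. The only property needed is that linearly independent vectors $k$ give linearly independent forms $\xi\mapsto k\circ\xi$. Isotropic vectors require no separate treatment.

\item Let $d=3$, and suppose that the surface contains a line. The indicator function of that line shows that $\mathcal{R}^*(r\to p)\lesssim1$ requires $\frac1r+\frac2p\leq1$. So at $p=\frac{10}3$ the range $r>\frac52$ in Theorem \ref{thm:refined} is optimal, except possibly for its endpoint.

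At that endpoint, \eqref{eq:refined} gives the restricted type estimate $\|(1_Sd\sigma)^\vee\|_{L^{10/3}}\leq3\sigma(S)^{2/5}$. Marcinkiewicz interpolation \cite[Chapter V]{SW} with the Stein-Tomas estimate at $(r,p)=(2,4)$ then gives
\[
\mathcal{R}^*\Big(r\to\frac{2r}{r-1}\Big)\lesssim_r1\qquad\text{for }2\leq r<\tfrac52 .
\]
This contains the $L^{9/4}\to L^{18/5}$ estimate of \cite{LewK}, as well as the refinement obtained there from sum-product theory.

\item In the cases from the introduction where an exponent $p$ is already known with $r=2$, Theorem \ref{thm:refined} does not recover that value of $r$. It also falls short of the conjectured exponent $p=\frac{2d}{d-1}$.
\end{enumerate}

\section{Summary of exponents}

The table lists pairs for which $\mathcal{R}^*(r\to p)\lesssim1$, when $d$ is odd and $-1$ is a square in $\F$.

\begin{center}
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{|l|l|l|l|}
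\hline
Source & $d=3$ & $d=5$ & General odd $d$\\
\hline
Stein-Tomas \cite{MT} & $p=4,\ r=2$ & $p=3,\ r=2$ & $p=\frac{2d+2}{d-1},\ r=2$\\
Lewko \cite{LewK} & $p=\frac{18}5-\delta,\ r=\frac94+\delta'$ & $p>\frac{47}{16},\ r=3$ & $p=\frac{2d+2}{d-1}-\delta_d,\ r=\frac{2d+2}{d-1}$\\
Theorem \ref{thm:refined} & $p=\frac{10}3,\ r>\frac52$ & $p=\frac{14}5,\ r>\frac73$ & $p=\frac{2d+4}{d},\ r>\frac{2d+4}{d+1}$\\
Conjectured & $p=r=3$ & $p=r=\frac52$ & $p=r=\frac{2d}{d-1}$\\
\hline
\end{tabular}
\end{center}

\end{document}
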